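\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\fin}{\hfill$\Box$\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\ent}{\operatorname{ent}}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\title{On the isomorphism of random walks over the shift and application to non-compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Gordin's decomposition \cite{gordin}, on which Bouleau \cite{bouleau} founds the error analysis of integration by the shift, exchanges a function for a simpler one at the price of a coboundary. Suppose that we may also recode the underlying independent variables by an isomorphism of the shift. Which functions can then be exchanged for one another? We study this for functions of one coordinate with values in a locally compact group, that is, for random walks. Under a Liouville condition, and with no moment assumption, we prove that two walks are isomorphic if and only if the shifts have the same entropy and the walks can be coupled so as to be at bounded distance during a positive proportion of the time.

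For the trivial group this is Ornstein's theorem \cite{ornstein}. For a compact group the coupling condition is empty, and one finds a case of Rudolph's theory of compact extensions \cite{rudolph}. For $\Z$ and $\Z^2$, Aaronson and Keane \cite{ak} proved under moment conditions that recurrent walks are isomorphic as transformations preserving an infinite measure. Their isomorphisms are not required to commute with translations. Ours do commute with them, and so carry along every skew product driven by the walk, among them the random walks in random scenery, whose invariants are studied in \cite{austin1}.

Our plan is as follows.

\medskip
1. The isomorphism theorem

\hspace{0.5cm} 1.1. Coincidence at sparse times

\hspace{0.5cm} 1.2. Coding each walk from the other

\hspace{0.5cm} 1.3. Removal of the auxiliary variables

2. Criteria for the existence of a coupling

\hspace{0.5cm} 2.1. Case of an arbitrary group

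\hspace{0.5cm} 2.2. Case of abelian groups

\hspace{0.5cm} 2.3. Case of an infinite sum of groups of order two

\medskip
In the first part, a coupling at bounded distance is turned into one where the walks are exactly equal, with high probability, at any prescribed and widely spaced times. Using this at a sequence of scales, we code each walk from the other and some independent noise. The noise is then removed by means of theorems of Thouvenot and Austin. The use of markers goes back to Keane and Smorodinsky \cite{ks}, and the successive coupling of bridges to Koml\'os, Major and Tusn\'ady \cite{kmt}.

The second part compares the coupling condition with the total variation distance $\Delta_n$ between the two walks at time $n$. The convergence of $\sum\Delta_n/n$ is sufficient on any group. On abelian groups the convergence of $\sum\Delta_n/(n\log\log n)$ is necessary. An example shows that a power of $\log\log n$ is really needed here. We do not determine the best power, which lies between $1/2$ and $1$.

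\section{The isomorphism theorem}

Let $G$ be a locally compact second countable group with identity $e$. Convolution is written as a product, and $\|\cdot\|$ is the total variation norm. A maximal coupling of two laws $\alpha,\beta$ is one in which they differ with probability $\frac12\|\alpha-\beta\|$; it can be chosen measurably in $\alpha$ and $\beta$.

Let $(E,m)$ and $(E',m')$ be standard probability spaces. The coordinates of $(E,m)^\Z$ and $(E',m')^\Z$ are denoted by $X_n$ and $Y_n$, and both shifts by $\tau$, with $X_n\circ\tau=X_{n+1}$. The Shannon entropy $H(m)$ is infinite when $m$ is not purely atomic. Let $f:E\to G$ and $g:E'\to G$ be measurable, with laws $\mu$ and $\nu$. We put
$$S_{a,b}=f(X_a)\cdots f(X_{b-1}),\qquad S'_{a,b}=g(Y_a)\cdots g(Y_{b-1}),$$
and $S_n=S_{0,n}$, $S'_n=S'_{0,n}$. We identify $f$ with $f(X_0)$ and $g$ with $g(Y_0)$.

A function of the form $h^{-1}f\,(h\circ\tau)$, with $h$ measurable and $G$-valued, is {\bf cohomologous} to $f$. We call $f$ and $g$ {\bf isomorphic} if $g\circ\Phi$ is cohomologous to $f$ for some isomorphism $\Phi$ of the two shifts. In that case, for any measure preserving right action of $G$, the map $(\omega,y)\mapsto(\Phi\omega,yh(\omega))$ conjugates the skew product $(\omega,y)\mapsto(\tau\omega,yf(\omega))$ to the one built on $g$.

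Our hypothesis on a law $\mu$ is the aperiodic Liouville property
\begin{equation}\label{L}
\lim_{n\to\infty}\|\delta_x\mu^n\delta_y-\mu^n\|=0\qquad\mbox{for all }x,y\in G.
\end{equation}
On a countable abelian group it means only that the differences of points of the support generate the group. On $\R^d$ it holds as soon as a power of $\mu$ is not singular. It holds on a countable nilpotent group if $\mu$ is symmetric, its support generates the group and $\mu(e)>0$. Every countable amenable group carries such laws. See \cite{derriennic}, \cite{kv} for these facts.

\begin{theorem}\label{main}
Let $\mu$ and $\nu$ satisfy (\ref{L}). The following conditions are equivalent.

a) For some coupling of the two walks and some compact set $K\subset G$,
$$\limsup_{N\to\infty}\frac1N\sum_{n<N}\PP(S_n^{-1}S'_n\in K)>0.$$

b) There is a stationary sequence $(X_n,Y_n,h_n)_{n\in\Z}$, where $X$ and $Y$ have their given laws and $h_n\in G$, such that
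\begin{equation}\label{cob}
g(Y_n)=h_n^{-1}f(X_n)\,h_{n+1}.
\end{equation}

c) For every $\eps>0$ there is an integer $M(\eps)$ with the following property. Whenever $0=t_0<t_1<\cdots<t_r$ and all $t_{i+1}-t_i\ge M(\eps)$, the walks can be coupled so that $\PP(S_{t_i}\ne S'_{t_i})\le\eps$ for each $i$.

Moreover, $f$ and $g$ are isomorphic if and only if these conditions hold and $H(m)=H(m')$, this value being finite or infinite.
\end{theorem}

An isomorphism preserves entropy and provides a sequence as in b). We have therefore to prove the three equivalences and to construct the isomorphism.

\subsection{Coincidence at sparse times}

We give $E$ and $E'$ Polish topologies for which $f$ and $g$ are continuous. The set of couplings of $X$ and $Y$ is then weakly compact.

\medskip
\noindent{\bf Proof of c)$\Rightarrow$a)}. Take $t_i=iM$ with $M\ge M(\eps)$ and let $r\to\infty$. The events $\{S_n=S'_n\}$ are closed, so a weak limit satisfies
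\begin{equation}\label{grid}
\PP(S_{iM}\ne S'_{iM})\le\eps\qquad\mbox{for all }i\ge0.
\end{equation}
This gives a) with $K=\{e\}$.\fin

\noindent{\bf Proof of a)$\Rightarrow$b)}. The variables $h_n=S_n^{-1}S'_n$ satisfy $h_{n+1}=f(X_n)^{-1}h_ng(Y_n)$. This relation remains closed when $h_n$ is allowed to range over the compact space $G\cup\{\infty\}$, the point $\infty$ being fixed by translations. A suitable weak limit of Ces\`aro averages of the shifted laws is stationary and satisfies $\PP(h_0\in K)>0$. Extend it to negative times and condition on the invariant event $\{h_0\ne\infty\}$. The laws of $X$ and $Y$ are unchanged, because they are ergodic.\fin

\noindent{\bf Proof of b)$\Rightarrow$c)}. We blur the two positions so that they become equal, and then undo the blurring in the same way for both walks.

Let $\eta=\eps/10$. By (\ref{L}) and dominated convergence, a large power $\lambda$ of $\mu$ satisfies $\E\|\delta_{h_0}\lambda-\lambda\|\le\eta$. Next choose $M$ so that for $n\ge M$
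\begin{equation}\label{blur}
\int\big(\|\mu^n\delta_x-\mu^n\|+\|\delta_{x^{-1}}\mu^n-\mu^n\|\big)\lambda(dx)\le\eta,
\end{equation}
and likewise for $\nu$. Extend $(t_i)$ to $i\in\Z$ with gaps at least $M$. Define positions by $P_0=e$, $P_i^{-1}P_{i+1}=S_{t_i,t_{i+1}}$ and $P'_i=P_ih_{t_i}$. By (\ref{cob}) the increments of $P'$ are the $S'_{t_i,t_{i+1}}$. We shall modify $P$ and $P'$ at the odd indices without changing the law of either sequence of increments.

Given $(P,P')$, draw independent pairs $(\xi_i,\xi'_i)$, $i$ odd, with both marginals equal to $\lambda$ and with $\xi_i$ and $h_{t_i}\xi'_i$ maximally coupled. Put $Q_i=P_i\xi_i$ and $Q'_i=P'_i\xi'_i$. Then $\PP(Q_i\ne Q'_i)\le\eta$. Let
$$A_i=(P_{i-1}^{-1}Q_i,\;Q_i^{-1}P_{i+1}).$$
The $\xi_i$ are independent of each other and of $P$, so the pairs $(A_i,\xi_i)$, $i$ odd, are independent. By (\ref{blur}), the law of $(A_i,\xi_i)$ is within $2\eta$ of $\mu^{t_i-t_{i-1}}\otimes\mu^{t_{i+1}-t_i}\otimes\lambda$. The conditional law $\pi_i$ of $\xi_i$ given $A_i$ therefore satisfies $\E\|\pi_i-\lambda\|\le4\eta$. Define $A'_i$ and $\pi'_i$ in the same way from $P'$ and $\xi'$; the same statements hold for them.

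Given everything so far, draw independent pairs $(\zeta_i,\zeta'_i)$ from maximal couplings of $\pi_i$ and $\pi'_i$. Replace $P_i$ by $Q_i\zeta_i^{-1}$ and $P'_i$ by $Q'_i(\zeta'_i)^{-1}$. The sequence $(A_i,\zeta_i)$ has the law of $(A_i,\xi_i)$ and determines the increments of the new $P$. Their law is thus preserved, and the same is true for $P'$. Now $\PP(P_i\ne P'_i)\le5\eta$ for each odd $i$.

At even indices nothing has moved, so there $P_i^{-1}P'_i$ still has the law of $h_0$. We apply the same operation to the even indices, which leaves the odd ones fixed. In the end $P_0^{-1}P_i=(P'_0)^{-1}P'_i$ with probability at least $1-10\eta$. It remains to draw $X$ and $Y$ from their conditional laws given these increments.\fin

We shall need c) for bridges. With times as in c), let $\alpha_s$ be a version of the law of $(S_{t_1},\dots,S_{t_{r-1}})$ given $S_{t_r}=s$, and let $\beta_s$ be its analogue for $S'$.

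\begin{lemma}\label{bridge}
Under c), put $\rho=\mu^{t_r}\vee\nu^{t_r}$. There are couplings $\kappa_s(dz,dz')$ of $\alpha_s$ and $\beta_s$, measurable in $s$, such that
$$\int\kappa_s(z_i\ne z'_i)\,\rho(ds)\le3\eps\qquad\mbox{for each }i.$$
\end{lemma}
\noindent{\bf Proof}. Restrict the coupling of c) to the event $S_{t_r}=S'_{t_r}$, and disintegrate it over this common value as $\rho(ds)\gamma_s(dz,dz')$. For $\rho$-almost every $s$, the marginals of $\gamma_s$ are bounded by $\alpha_s$ and $\beta_s$; put $\gamma_s=0$ for the other $s$. Complete $\gamma_s$ to a coupling by adding the normalized product of the two remainders. Since $\rho(G)\le1+\eps$ and the restricted coupling has mass at least $1-\eps$, the added mass has $\rho$-integral at most $2\eps$. The part $\gamma_s$ contributes at most $\eps$.\fin

\subsection{Coding each walk from the other}

\begin{proposition}\label{coding}
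Under c), there is a stationary sequence $W=(X,Y,h)$ as in b) whose law can be realized in both of the following ways:

(i) $(Y,h)$ is a shift-equivariant function of $X$ and of an i.i.d. sequence independent of $X$;

(ii) $(X,h)$ is a shift-equivariant function of $Y$ and of an i.i.d. sequence independent of $Y$.
\end{proposition}
\noindent{\bf Proof}. Choose integers $M_k\ge M(2^{-k})$ increasing to infinity, and let $(U_n)$ be independent uniform variables. Call $n$ a $k$-cut if $U_n$ is the smallest of the $U_j$ with $|j-n|\le M_k$. An interval $[a,b)$ between consecutive $k$-cuts is a $k$-block. Its length exceeds $M_k$, and each $(k+1)$-block is a union of $k$-blocks. A given site is a $k$-cut for finitely many $k$ only, so the $k$-blocks $I_k=[a_k,b_k)$ containing $0$ increase to $\Z$. We argue conditionally on $U$.

\smallskip
{\it A symmetric rule.} For every block $I=[a,b)$ and every $s\in G$ we define a law $\Gamma_I(s)$ for a pair of words $(X_I,Y_I)$. If $I$ is a $1$-block, the words are independent, with their conditional laws given $S_{a,b}=s$ and $S'_{a,b}=s$ respectively.

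If $I$ is a $(k+1)$-block, we give both walks the position $e$ at $a$ and $s$ at $b$. We draw their positions $(z,z')$ at the interior $k$-cuts from the coupling $\kappa_s$ of Lemma \ref{bridge}, with $\eps=2^{-k}$. A $k$-block $J\subset I$ is called good if the two positions agree at both of its ends. The blocks $J$ are then filled independently. In a good one we use $\Gamma_J$ at the common increment. In the others we draw the two words independently, each from its conditional law given its own increment.

By induction, the first marginal of $\Gamma_I(s)$ is a version of the law of $X_I$ given $S_{a,b}=s$, and the second is a version of the law of $Y_I$ given $S'_{a,b}=s$. Put
$$\Gamma_I^\mu=\int\Gamma_I(s)\,\mu^{|I|}(ds),\qquad\Gamma_I^\nu=\int\Gamma_I(s)\,\nu^{|I|}(ds).$$
By c), for a $k$-block $I$ we have
\begin{equation}\label{close}
\|\Gamma_I^\mu-\Gamma_I^\nu\|\le\|\mu^{|I|}-\nu^{|I|}\|\le2^{1-k}.
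\end{equation}

{\it Realization from $X$.} Let $X$ be given. We attach a word $Y^I$ to every block $I$. Each draw below is made with a fresh uniform variable, indexed by the left end and the level of the block.

For a $1$-block, read $s=S_{a,b}$ on $X$ and draw $Y^I$ from the law of $Y_I$ given $S'_{a,b}=s$. For a $(k+1)$-block, read $s$ and $z$ on $X$ and draw $z'$ from $\kappa_s(\,\cdot\,|z)$. On each good $J\subset I$ let $Y^I$ be the word $Y^J$ already constructed. On the other $J$ draw a new word, given the increment prescribed by $z'$.

Then $(X_I,Y^I)$ has law $\Gamma_I^\mu$. Indeed, by induction, given $(s,z)$ the pairs $(X_J,Y^J)$ are independent with laws $\Gamma_J$ at their increments, and $z'$ is conditionally independent of them.

By Lemma \ref{bridge}, $I_k$ fails to be good with probability at most $6\cdot2^{-k}$. Also, the word $Y^{I_{k+1}}$ does have the positions $z'$ at the cuts, except with probability $O(2^{-k})$. Indeed this holds almost surely when $s$ has law $\nu^{|I_{k+1}|}$, and we can use (\ref{close}). By the Borel--Cantelli lemma, for all large $k$ the word $Y^{I_{k+1}}$ extends $Y^{I_k}$, and the sequence $Y$ so defined satisfies $S'_{a_{k+1},a_k}=S_{a_{k+1},a_k}$. Hence
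$$h_n=S_{a_k,n}^{-1}\,S'_{a_k,n}$$
does not depend on $k$ for large $k$, and it satisfies (\ref{cob}). Any two sites eventually belong to the same block, so the construction commutes with the shift.

\smallskip
{\it Conclusion.} Outside an event of probability $O(2^{-k})$, the restriction of $(X,Y,h)$ to $I_k$ is a sample of $\Gamma^\mu_{I_k}$, completed by the last formula. The construction starting from $Y$ has the same property with $\Gamma^\nu_{I_k}$. Letting $k\to\infty$ in (\ref{close}), we see that both constructions give the same law to $(X,Y,h)$. In particular $X$ and $Y$ both have the required laws.\fin

\subsection{Removal of the auxiliary variables}

We use the same letter for a stationary sequence and for the system it generates, and write $\ent$ for the entropy of a system. The letter $B$ stands for a Bernoulli shift, with entropy in $[0,\infty]$. We use three known theorems.

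\smallskip
(O) Bernoulli shifts of equal entropy are isomorphic (Ornstein \cite{ornstein}).

(T) If $Z$ is ergodic, every factor of $Z\times B$ containing $Z$ splits as $Z\times B'$ (Thouvenot \cite{thouvenot}; see also \cite{dp}).

(A) If $Z_0$ is a factor of an ergodic system $X$ and $\eps>0$, there is a factor $Z\supset Z_0$, of relative entropy less than $\eps$ over $Z_0$, such that $X=Z\times B$ (Austin \cite{austin2}, Theorem A).

\begin{lemma}\label{split}
Let $\mu$ satisfy (\ref{L}) and let $\eps>0$. There is a splitting $X=Z\times B$ such that $f$ is cohomologous to a $Z$-measurable function and

(i) $\ent Z<\eps$ if $H(m)<\infty$,

(ii) $\ent B=\infty$ if $H(m)=\infty$.
\end{lemma}
\noindent{\bf Proof}. Let $A$ be an event of positive probability. Put $u=S_T$, where $T\ge0$ is the time of the first visit to $A$. The function $f_A=u^{-1}f\,(u\circ\tau)$ equals $e$ outside $A$, and on $A$ it is the product of the steps up to the next visit. By (A), it suffices to find $A$ and a factor $Z_0$ making $f_A$ measurable, with $\ent Z_0$ small in case (i) and $\ent(X|Z_0)=\infty$ in case (ii).

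We first recall an argument from the entropy theory of random walks \cite{kv}. Let $\xi_n=\xi(X_n)$ take finitely many values. By (\ref{L}), the law of $(\xi_0,S_n)$ approaches a product law in total variation, so the mutual information $I(\xi_0;S_n)$ tends to $0$. By approximation this remains true if $\xi_0$ merely has finite entropy. The chain rule and independence give
\begin{equation}\label{info}
I(\xi_0,\dots,\xi_{r-1};S_r)\le\sum_{i<r}I(\xi_i;S_r,X_0,\dots,X_{i-1})=\sum_{n=1}^rI(\xi_0;S_n)=o(r).
\end{equation}

(i) With $\xi_n=X_n$, (\ref{info}) says that $H(S_r)=o(r)$. Let $\zeta$ record the word $X_0\dots X_{r-1}$ and the times of the visits to $A$ in $[0,r)$ if there is such a visit, and let $\zeta$ be a fixed symbol otherwise. The factor $Z_0$ generated by $f_A$ is determined by the translates of $(S_r,\zeta)$ under $\tau^r$. Thus $r\ent Z_0\le H(S_r)+H(\zeta)$. For fixed $r$, $H(\zeta)\to0$ as $\PP(A)\to0$, because the word has finite entropy. We take $r$ large and then $\PP(A)$ small.

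(ii) Put $\omega_n=1_C(X_n)$, where $0<m(C)<1$. We shall take $A$ measurable with respect to $\omega$, and $Z_0$ generated by $\omega$ and $f_A$. For $\xi$ taking finitely many values, let $\psi(\omega)$ be the value of $\frac1rH(\xi_0,\dots,\xi_{r-1}|S_r)$ under the conditional law given $\omega$. It is a bounded function, and by (\ref{info})
$$\E\psi\ge H(\xi_0)-\log2-o(1)\qquad(r\to\infty).$$
Cut $\Z$ into the intervals $[jr,(j+1)r)$. Condition on $\omega$, on the product of the steps over each interval, and on the whole word in each interval containing a visit to $A$. These data determine $Z_0$, and leave the words in the other intervals independent. Hence
\begin{equation}\label{rel}
\ent(X|Z_0)\ge\E[\psi\,;\mbox{ no visit to $A$ in }[0,r)].
\end{equation}
For each $j\ge1$ choose $\xi$ and $r=r_j$ so that the corresponding $\psi_j$ has mean at least $4^j$. Rokhlin's lemma provides $\omega$-measurable sets $T_j$ of measure $2^{-j-1}$ which are as nearly invariant as we wish. By the mean ergodic theorem we can arrange that
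$$\E\Big[\psi_j\,;\bigcap_{0\le i<r_j}\tau^{-i}T_j\Big]\ge2^{-j-2}4^j.$$
The complement $A$ of $\bigcup_jT_j$ has measure at least $1/2$, and (\ref{rel}) gives $\ent(X|Z_0)=\infty$.\fin

\noindent{\bf End of the proof of Theorem \ref{main}}. Assume c) and $H(m)=H(m')=H$. Let $W$ be given by Proposition \ref{coding}. Let $X=Z\times B$ and $Y=Z'\times B'$ be given by Lemma \ref{split}, with $f$ cohomologous to a function $\tilde f$ on $Z$, and $g$ to a function $\tilde g$ on $Z'$.

Suppose $H=\infty$. By (T), $W=X\times B_1=Z\times B\times B_1$. By (O) there is an isomorphism of $X$ with $W$ which is the identity on $Z$. In the same way there is one of $Y$ with $W$ which is the identity on $Z'$. As $\tilde f$ and $\tilde g$ are cohomologous on $W$, this case is settled.

Suppose $H<\infty$. Then $\mu$ is atomic, and (\ref{L}) forces $G$ to be countable. If $H=0$ the group is trivial, so let $H>0$ and take $\eps=H/2$ in Lemma \ref{split}. On $W$ we have $\tilde h\circ\tau=\tilde f^{-1}\tilde h\tilde g$ for some measurable $\tilde h$. Let $V$ be the factor of $W$ generated by $Z$, $Z'$ and $\tilde h$. Given $Z\vee Z'$, the single value $\tilde h\in G$ determines all its translates. The fibres of $V$ over $Z\vee Z'$ are therefore countable, and
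$$\ent V=\ent(Z\vee Z')<H.$$
Now $V$ contains $Z$ and is a factor of the product of $Z$ with a Bernoulli shift. By (T), $V=Z\times B_1$. Let $B_2$ have entropy $H-\ent V$. Then $\ent B=\ent B_1+\ent B_2$, so (O) gives an isomorphism of $X$ with $V\times B_2$ which is the identity on $Z$. Likewise there is one of $Y$ with $V\times B_2$ which is the identity on $Z'$. Since $\tilde f$ and $\tilde g$ are cohomologous on $V$, the theorem is proved.\fin

\noindent{\bf Remark}. In \cite{bouleau} the Wiener space is written as a product on which the shift is the Brownian scaling of ratio $2$. With this choice of $E=E'$, the map $\Phi$ is an automorphism of Wiener space commuting with that scaling.

\section{Criteria for the existence of a coupling}

Throughout this part $\mu$ and $\nu$ satisfy (\ref{L}). We write $\mu\sim\nu$ when the equivalent conditions of Theorem \ref{main} hold, and put
$$\Delta_n=\|\mu^n-\nu^n\|.$$

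\subsection{Case of an arbitrary group}

\begin{proposition}\label{suff}
If $\sum_n\Delta_n/n<\infty$, then $\mu\sim\nu$.
\end{proposition}
\noindent{\bf Proof}. Averaging the inequality $\Delta_N\le\Delta_n+\Delta_{N-n}$ over $N/4\le n\le3N/4$ shows that $\sum_j\Delta_{2^j}<\infty$.

We use the dyadic scheme of \cite{kmt}, with maximal couplings. Couple $S_{2^K}$ and $S'_{2^K}$ maximally, then draw the positions at the midpoints of smaller and smaller dyadic intervals. When the walks agree at both ends of an interval of length $2n$, with increment $s$, couple maximally the conditional laws $\alpha_s,\beta_s$ of the midpoint. Otherwise draw the two midpoints independently. The law of $s$ on the event of agreement is bounded by $\mu^{2n}$. So agreement at the ends and disagreement at the midpoint has probability at most
$$\int\|\alpha_s-\beta_s\|\,\mu^{2n}(ds)\le2\Delta_n+\Delta_{2n}\le4\Delta_n.$$
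For every multiple $t\le2^K$ of $2^k$ it follows that $\PP(S_t\ne S'_t)\le4\sum_{j\ge k}\Delta_{2^j}$. Fix $k$ so that this is less than $1/2$ and let $K\to\infty$. A weak limit satisfies a).\fin

\noindent{\bf Example 1}. Let $G$ be a finitely generated torsion-free nilpotent group with growth exponent $D$. Consider symmetric, finitely supported laws with $\mu(e)>0$ whose support generates $G$. Alexopoulos \cite{alex} proves a Gaussian upper bound for $\mu^n$ and the estimate
$$\sup_x|\mu^n(x)-p_n(x)|=O(n^{-(D+1)/2}).$$
Here $p_n$ is a heat kernel which, for symmetric $\mu$, depends only on the covariance of the image of $\mu$ in $(G/[G,G])\otimes\R$. If $\mu$ and $\nu$ have the same covariance, summing over a ball of radius $C\sqrt{n\log n}$ gives $\Delta_n=O(n^{-1/3})$. Conversely, b) and the central limit theorem force the covariances to be equal. Thus {\it these walks are classified up to isomorphism by entropy and by the covariance in the abelianization}.

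\subsection{Case of abelian groups}

\begin{theorem}\label{nec}
If $G$ is abelian and $\mu\sim\nu$, then
$$\sum_{n\ge3}\frac{\Delta_n}{n\log\log n}<\infty.$$
\end{theorem}

We write the group additively. The test functions we use vary slowly along the walk, whatever its law.

\begin{lemma}\label{slow}
Let $|F_0|\le1$, $F(x)=\int F_0(x+y)\mu^n(dy)$ and $u_t=F(S_{t+n}-S_t)$. Then $\|u_t-u_s\|_{L^2}\le2\sqrt{|t-s|/n}$.
\end{lemma}
\noindent{\bf Proof}. Let $d_j$ be the increments of the martingale $\E[F_0(S_{2n})|X_0,\dots,X_{j-1}]$. Since $S_{2n}$ is a symmetric function of its steps, integrating $d_{j+1}$ with respect to $X_0$ gives a copy of $d_j$. So $\E d_j^2$ increases with $j$. The sum of these $2n$ numbers is at most $1$, whence $\E d_j^2\le1/n$ for $j\le n$.

We may suppose $\ell=|t-s|\le n$. The variables $u_s$ and $u_t$ have the same conditional expectation given their $n-\ell$ common steps. By the preceding bound each is within $\sqrt{\ell/n}$ of it in $L^2$.\fin

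\noindent{\bf Proof of Theorem \ref{nec}}. Put $D(n)=\|(\mu^n-\nu^n)\mu^n\nu^n\|$ and $M=M(1/24)$. We first show, for $L=M$ and for $L=M+1$, that
\begin{equation}\label{D}
\sum_{k\ge2}\frac1{\log k}\ \max_{2^k\le n<2^{k+1}}D(Ln)<\infty.
\end{equation}
For this we replace $\mu,\nu$ by $\mu^L,\nu^L$ and $L$ by $1$. By (\ref{grid}) we then have a coupling with $\PP(S_s\ne S'_s)\le1/24$ for all $s$.

Let $t$ be an independent uniform integer in $[0,2^K)$, and $Q_j$ the dyadic interval of length $2^j$ containing it. Let $w_j$ be the proportion of times in $Q_j$ at which the walks disagree. This is a reversed martingale. With $v_j=\E w_j^2$ we thus have $\E(w_i-w_j)^2=v_i-v_j$ for $i\le j\le K$.

Let $2^k\le n<2^{k+1}$, $1\le b\le k$ and $k+b\le K$. Choose $|F_0|\le1$ so that the function $F(x)=\int F_0(x+y)(\mu^n\nu^n)(dy)$ satisfies $\int F\,d(\mu^n-\nu^n)=D(n)$. Put $u_s=F(S_{s+n}-S_s)$ and $u'_s=F(S'_{s+n}-S'_s)$. Lemma \ref{slow} applies to both sequences.

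The event $A=\{w_{k+b}\le1/12\}$ has probability at least $1/2$ and depends on $t$ only through $Q_{k+b}$. Each of $u,u'$ is $n$-dependent, so its average over $Q_{k+b}$ has variance at most $2^{2-b}$. Therefore, $C$ denoting absolute constants,
\begin{equation}\label{test}
\tfrac12D(n)\le\E[u_t-u'_t\,;A]+C2^{-b/2}.
\end{equation}

Consider $Q=Q_{k-b}$ and the one or two dyadic intervals of the same length which meet $Q+n$. They all lie in $Q_{k+b}$, except with probability at most $C2^{-b}$. The probability that $A$ occurs and that one of them, lying in $Q_{k+b}$, has a proportion of disagreement above $1/6$ is at most
$$3\,\PP(w_{k-b}-w_{k+b}>1/12)\le432\,(v_{k-b}-v_{k+b}).$$
On the rest of $A$, the walks agree both at $s$ and at $s+n$ for at least half of the $s\in Q$. For those $s$ we have $u_s=u'_s$, so that
$$|u_t-u'_t|\le\frac2{|Q|}\sum_{s\in Q}\big(|u_t-u_s|+|u'_t-u'_s|\big).$$
By Lemma \ref{slow} the right side has expectation at most $C2^{-b/2}$. Now (\ref{test}) gives
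$$D(n)\le C(v_{k-b}-v_{k+b})+C2^{-b/2}.$$
Take $b=\lceil4\log_2k\rceil$, divide by $\log k$ and sum over $k$. Each difference $v_j-v_{j+1}$ occurs for $O(\log j)$ values of $k$, all comparable to $j$. The sum is therefore bounded independently of $K$, which proves (\ref{D}).

We return to the original laws. Every large $n$ is a sum of eight integers $n_i=n/8+O(1)$, each a multiple of $M$ or of $M+1$. By telescoping,
$$\mu^n-\nu^n=\sum_{i=1}^8(\mu^{n_i}-\nu^{n_i})\mu^{p_i}\nu^{q_i},\qquad p_i+q_i=n-n_i\ge4n_i.$$
The $i$-th term contains a factor $\mu^{2n_i}$ or $\nu^{2n_i}$, which is within $\Delta_{n_i}$ of $\mu^{n_i}\nu^{n_i}$. Its norm is thus at most $D(n_i)+\Delta_{n_i}^2$. For $x_k=\max\{\Delta_n:2^k\le n<2^{k+1}\}$ and large $k$ we obtain
$$x_k\le y_k+8(x_{k-2}^2+x_{k-3}^2+x_{k-4}^2),\qquad\mbox{where }\sum_k\frac{y_k}{\log k}<\infty.$$
By c), $x_k\to0$. The quadratic terms can therefore be absorbed in the partial sums of $\sum x_k/\log k$, and this series converges.\fin

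\noindent{\bf Example 2}. Let $\sigma$ be the density on $\R$ with Fourier transform $\exp(-|u|^\alpha)$, where $0<\alpha<2$. Let $\mu$ have density $(1+w)\sigma$, where $w$ is even and bounded, $w\ge-1/2$, $\int w\sigma=0$, and $w(x)=(\log|x|)^{-\gamma}$ for large $|x|$, with $\gamma>0$. We compare $\mu$ with $\nu=\sigma$.

As $\mu\ge\sigma/2$, each $\mu^i\sigma^{n-1-i}$ has the convolution factor $\sigma^{[n/4]}$, apart from an exponentially small mass. Telescoping and the symmetry of $w\sigma$ give
$$\Delta_n\le Cn\int\min(1,x^2n^{-2/\alpha})|w|\sigma\,dx+Ce^{-cn}\le C'(\log n)^{-\gamma}.$$
Evaluating the Fourier transforms at $n^{-1/\alpha}$ gives a lower bound of the same order. Hence {\it the walk is isomorphic to the stable walk if and only if $\gamma>1$}, although its entropy and its scaling limit do not depend on $\gamma$.

\subsection{Case of an infinite sum of groups of order two}

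One might expect the condition of Proposition \ref{suff} to be necessary. It is not, because moving the time of one large jump can act on many scales at once.

\begin{proposition}\label{ex}
On the direct sum of countably many copies of $\Z/2\Z$ there are laws $\mu\sim\nu$ of full support such that
$$\sum_{n\ge3}\frac{\Delta_n}{n(\log\log n)^\beta}=\infty\qquad\mbox{for every }\beta\in[0,1/2).$$
\end{proposition}
\noindent{\bf Proof}. We first work on $(\Z/2\Z)^p$, with integers $a,p\ge2$. For $1\le k\le p$ put
$$\chi_k(x)=(-1)^{x_k},\qquad r_k=2^{-a-k},\qquad q=2^{-a-p},\qquad\varphi=\sum_{k=1}^p2^{-k}\chi_k.$$
For $0\le\theta\le1$ define a step law $\mu_\theta$ as follows. With probability $q$ the step has density $1+\theta\varphi$ with respect to the uniform law. Otherwise its coordinates are independent, the $k$-th being $1$ with probability $r_k/2$. The mean of $\chi_k$ is
$$\rho_k(\theta)=(1-q)(1-r_k)+q\theta2^{-k}\le1-r_k.$$
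For $2^{a+k-1}\le n\le2^{a+k}$ we have $\rho_k(1)^n-\rho_k(0)^n\ge nq2^{-k}\rho_k(0)^n\ge2^{-p-5}$. Thus
\begin{equation}\label{low}
\|\mu_1^n-\mu_0^n\|\ge2^{-p-5}\qquad(2^a\le n\le2^{a+p}).
\end{equation}

Let $\Psi$ be a function of the positions at times $0,\dots,N$ which varies by at most $1$ when one position is changed. Let $V$ and $V'$ be independent $\mu_\theta$-walks with uniform starting points. Put $V^i=(V_0,\dots,V_{i-1},V'_i,\dots,V'_N)$, so that $V^{N+1}=V$. Differentiating the law of each step in turn,
$$\frac d{d\theta}\E\Psi(V)=q\sum_{i=1}^N\E[\Psi(V^i)\varphi(V'_i-V_{i-1})].$$
We write the last factor as a difference, in the manner of Gordin's decomposition. Put $J_0=0$ and
$$J_i=\sum_{k=1}^p2^{-k}\sum_{j=1}^i\rho_k(\theta)^{i-j}\chi_k(V'_i-V_{j-1}).$$
Since the starting point is uniform, $V'_i-V'_{i-1}$ is independent of $V^i$. It follows that $\varphi(V'_i-V_{i-1})=J_i-\E[J_{i-1}|V^i]$. Also $\E[J_N|V]=0$. Summation by parts gives
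$$\frac d{d\theta}\E\Psi(V)=q\sum_{i=1}^N\E\big[(\Psi(V^i)-\Psi(V^{i+1}))J_i\big].$$
The paths $V^i$ and $V^{i+1}$ differ at one time only. The $p$ terms of $J_i$ are bounded by $2^{-k}/r_k=2^a$. They are orthogonal, because $V'_i$ is uniform and independent of $V$. The derivative is therefore at most $N2^{-p}\sqrt p$ in absolute value.

Integrate in $\theta$, apply Kantorovich duality for the Hamming distance, average over shifts and let $N\to\infty$. We obtain a stationary coupling $(P_n,P'_n)$ of the walks with steps $\mu_0$ and $\mu_1$ such that
\begin{equation}\label{up}
\PP(P_0\ne P'_0)\le2^{-p}\sqrt p.
\end{equation}

For each $p\ge2$ take $\lceil2^pp^{-3/2}(\log p)^{-2}\rceil$ such components. List them by increasing $p$, with parameters $a_1=2$ and $a_{i+1}=a_i+p_i$. Let $\mu$ be the product of the laws $\mu_0$, and $\nu$ that of the laws $\mu_1$. The $i$-th component of a step is non-zero with probability at most $2^{1-a_i}$. So $\mu$ and $\nu$ are carried by the direct sum and have full support there; in particular they satisfy (\ref{L}).

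The bounds (\ref{up}) have a finite sum over the components. In the product coupling, $h_n=P'_n-P_n$ therefore belongs to the direct sum, and condition b) holds. Finally, $\log\log n\le Cp$ in the range of a component with parameter $p$. By (\ref{low}) the series of the statement is at least $c\sum_pp^{-1/2-\beta}(\log p)^{-2}=\infty$.\fin

\noindent{\bf Remark}. It remains open whether Theorem \ref{nec} holds with $\sqrt{\log\log n}$ in place of $\log\log n$, and whether it extends to non-abelian groups.

\end{document}
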